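\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\title[Floating bodies at almost every density.]%
{Non-circular planar bodies float in every position at almost every density.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\caZ}{\mathcal{Z}}

\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}

\begin{abstract}
Ulam asked whether a homogeneous solid which floats in every position must be round. We show that in the plane the answer is negative at almost every density: there are star-shaped counterexamples with real analytic boundary, and others whose boundary is $C^1$ but not $C^{1,1}$. They are built from spectral curves, by opening a distant node to a width proportional to its distance.
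\end{abstract}

\maketitle

\section{Introduction.}

Problem 19 of the Scottish Book \cite{Mau}, due to Ulam, asks whether a solid of uniform density which floats in every position must be a ball. The planar version concerns the cross-section of a long log. By a \emph{body} we mean a compact region $K$ bounded by a Jordan curve; holes are excluded because an annulus is a trivial solution. The body \emph{floats in every position at density $\delta\in(0,1)$} if, whenever a half-plane $\Pi$ contains the fraction $\delta$ of its area, the centroids of $K$ and $K\cap\Pi$ lie on a line perpendicular to $\partial\Pi$. This property is the same for $\delta$ and for $1-\delta$.

At density $1/2$ Auerbach \cite{Aue} found solutions depending on an arbitrary function, and they can be very irregular \cite{MarR}. Other densities are harder. Wegner \cite{Weg03,Weg07} found one-parameter families of solutions with dihedral symmetry, given by elliptic functions, along which the density varies. Bor, Levi, Perline and Tabachnikov \cite{BLPT} identified these curves as buckled rings, and related the problem to the Darboux transformation of the AKNS system. In the other direction, a convex solution is a disc if the submerged fraction of its perimeter is $1/3$ or $1/4$ \cite{BMO,Tab}, or $1/6$ \cite{AKZ}. Ryabogin, who answered Ulam's question in higher dimensions at density $1/2$ \cite{Rya22}, describes the planar problem at a general density as wide open \cite{Rya20}. We have found no earlier result which says how large, in measure, the set of densities admitting a counterexample is. Our aim is to show that it has full measure.

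Call a body \emph{$\eps$-round} if, in polar coordinates about its centroid, its boundary is the graph of $1+f(\vartheta)$ with $\|f\|_{C^1}<\eps$. Such a body is star-shaped.

\begin{theor}\label{th:ae}
There is a set $\caZ\subset(0,1)$ of Lebesgue measure zero with the following property. For every $\delta\in(0,1)\setminus\caZ$ and every $\eps>0$ there is an $\eps$-round body with real analytic boundary, not a disc, which floats in every position at density $\delta$. Further, at each such density these bodies occur in real families of every dimension, with no two members similar.
\end{theor}

The set $\caZ$ is a countable union of porous sets, so it is also meagre. By repeating the construction infinitely often we find that irregular solutions are not peculiar to density $1/2$.

\begin{theor}\label{th:rough}
For every $\delta\in(0,1)\setminus\caZ$ and every $\eps>0$ there is an $\eps$-round body which floats in every position at density $\delta$, and whose boundary is $C^1$ but not $C^{1,1}$.
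\end{theor}

An exceptional set cannot be avoided in these statements. A disc whose submerged arc subtends the angle $2\alpha$ has density
\[
\delta_0(\alpha)=(\alpha-\sin\alpha\cos\alpha)/\pi .
\]

\begin{theor}\label{th:isolated}
Let $\alpha/\pi\in(0,1/2)$ be a rational number with odd denominator. There is $\eps>0$ such that every $\eps$-round body which floats in every position at density $\delta_0(\alpha)$ is a disc.
\end{theor}

Ulam's question contains no convexity hypothesis, although many later authors add one. We do not claim that our bodies are convex, and we do not settle the convex version. Nor do we decide whether bodies far from the disc can float at the densities in $\caZ$.

The method comes from the work of Carberry and McIntosh \cite{CarM} on minimal Lagrangian tori in $\mathbb{CP}^2$, which follows \cite{EKT}. There the closing conditions ask that certain periods of a spectral curve be rational. They are solved by passing to a nodal curve, opening each node through a family of elliptic curves, and sending the nodes far apart to see that the period map has invertible differential. Nodes were opened in a similar way to construct closed vortex filaments in \cite{CalI}. We also use polynomial Killing fields, as in \cite{PinS}, and an identity for period-preserving deformations of a kind familiar from \cite{Kri,GriS,CarS}.

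By itself, that method gives no control on the size of the neighbourhood in which the periods can be prescribed, and a statement about almost every density needs such control. We obtain it as follows. To a solution of genus $g$ we add a node at distance about $n^2$, and open it to a width proportional to $n^2$. After rescaling, the closing conditions are analytic at $1/n=0$, where the curve splits into the old curve and an elliptic curve. This shows that the density sweeps out an interval of length comparable to $n^{-2}$, located next to a point labelled by a fraction with denominator $n$. Since $n^{-2}$ is the rate at which every irrational number can be approximated by fractions, these intervals cover almost all densities. The opened node produces ripples of large curvature but small slope, so the body remains nearly round.

\section{Spectral curves of floating bodies.}

\subsection{The closing conditions.}

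Fix $g\ge0$. Our parameters are $\alpha\in(0,\pi/2)$ and the real vector
\[
\bx=(r,\mu,z_1,t_1,\dots,z_g,t_g),\qquad 0<r<\mu .
\]
We suppose that the roots of $(z-z_j)^2+t_j$ lie in the interior of a closed disc $D_j$. The discs are disjoint, centred on the real axis and contained in $\operatorname{Re}z>0$, and they stay fixed when $\bx$ varies. Let $\omega_j$ be the square root of $(z-z_j)^2+t_j$ which is asymptotic to $z$ and holomorphic off the segment joining the roots. Put
\[
\eta=\sqrt{z+r}\,\prod_{j=1}^g\omega_j,\qquad A=\eta^2 .
\]
The spectral curve is $\eta^2=A(z)$, and it has a node when $t_j=0$. The function $\eta$ is single-valued on the complement $S$ of the segments and the ray $(-\infty,-r]$.

Consider the differentials
\[
dp=\frac{b_1\,dz}{\eta},\qquad dq=\frac{b_2\,dz}{(z+\mu)\eta},
\]
where $b_1=\frac\pi2z^g+\dots$ and $b_2=\frac\alpha2z^{g+1}+\dots$ are polynomials satisfying
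\begin{equation}\label{eq:norm}
\oint_{\partial D_j}dp=\oint_{\partial D_j}dq=0,\qquad
b_2(-\mu)=-\tfrac12\sqrt{\mu-r}\,\prod_j\omega_j(-\mu).
\end{equation}
We only use parameters for which the period matrix $(\oint_{\partial D_j}z^m\,dz/\eta)$, $0\le m<g$, is invertible. Then \eqref{eq:norm} determines $b_1$ and $b_2$, and they are real. Let $p,q$ be the primitives on $S$ which vanish at $-r$. A prime will denote $d/dz$.

The last condition in \eqref{eq:norm} says that $dq$ has residue $i/2$ at $-\mu$ on the upper side of the ray, and $-i/2$ on the lower side. The boundary values on the ray therefore satisfy
\begin{equation}\label{eq:jump}
p_++p_-=0,\qquad
q_++q_-=\begin{cases}0&\text{on }(-\mu,-r),\\ -\pi&\text{on }(-\infty,-\mu).\end{cases}
\end{equation}
This fixes the constant terms in the expansions at infinity:
\begin{equation}\label{eq:infty}
p=\pi\sqrt z+O(z^{-1/2}),\qquad q=\alpha\sqrt z-\tfrac\pi2+O(z^{-1/2}).
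\end{equation}
Near $-r$, both $p$ and $q$ are $\sqrt{z+r}$ times a holomorphic function. In $D_j$ we have
\begin{equation}\label{eq:local}
p=p_j+\omega_jP_j,\qquad q=q_j+\omega_jQ_j,
\end{equation}
with $p_j,q_j$ real constants and $P_j,Q_j$ holomorphic. For $t_j\neq0$ this holds because $dp$ and $dq$ are odd and exact on the double cover of $D_j$. For $t_j=0$ it holds because they have no residue. Since $p_j=\frac1{2\pi i}\oint_{\partial D_j}p\,dz/\omega_j$, and similarly for $q_j$, Cauchy's formula shows that everything in \eqref{eq:local} depends analytically on the parameters, also at $t_j=0$.

Given integers $n_j,k_j$, the \emph{closing conditions} are the $2g+2$ equations
\begin{equation}\label{eq:closing}
p(0)=\pi,\qquad q(0)=0,\qquad p_j=n_j\pi,\qquad q_j=k_j\pi\quad(1\le j\le g).
\end{equation}
Define $c$ by $q'/p'=\alpha/\pi+c/z+O(z^{-2})$. A \emph{branch of genus $g$} is a real analytic family $\bx(\alpha)$ of solutions of \eqref{eq:closing}, over an open interval of values of $\alpha$, along which
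\begin{enumerate}
\item[(i)] every $t_j$ is positive, $p'(0)>0$ and $c\neq0$;
\item[(ii)] the Jacobian of \eqref{eq:closing} with respect to $\bx$ is invertible.
\end{enumerate}
We call $\delta=q'(0)/p'(0)$ the \emph{density} of a solution.

For $g=0$ we have $\eta=\sqrt{z+r}$ and
\[
p=\pi\eta,\qquad q=\alpha\eta-\arctan\big(\eta/\sqrt{\mu-r}\big).
\]
The closing conditions read $\sqrt r=1$ and $\alpha\sqrt r=\arcsin\sqrt{r/\mu}$. Thus $r=1$, $\mu=1/\sin^2\alpha$ is a branch over $(0,\pi/2)$, with $c=-\cot\alpha/\pi$ and density $\delta_0(\alpha)$. We call it the \emph{circular branch}.

\subsection{The bodies belonging to a spectral curve.}

Let $\qi,\qj,\qk$ be the quaternion units. We regard complexified quaternions as $2\times2$ matrices, so that $|\cdot|^2$ extends to the determinant. The plane will be the span of $\qi$ and $\qj$, in which left multiplication by $\qk$ is rotation through a right angle.

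Write $z=\lambda^2$. Let $I(A)$ be the set of
\[
\xi=\lambda\xi_1(z)\qi+\lambda\xi_2(z)\qj+\xi_3(z)\qk,\qquad |\xi|^2=A,\qquad \xi_3(0)=\eta(0),
\]
where the $\xi_m$ are real polynomials, $\xi_1$ is monic of degree $g$, $\deg\xi_2<g$ and $\deg\xi_3\le g$. This set is compact. Let $\kappa$ be the coefficient of $z^g$ in $\xi_3$, and put $U=\frac12(\lambda\qi+\kappa\qk)$. The Lax equation $\partial_s\xi=[\xi,U]$ reads
\[
\partial_s\xi_1=\kappa\xi_2,\qquad \partial_s\xi_2=\xi_3-\kappa\xi_1,\qquad \partial_s\xi_3=-z\xi_2,
\]
and defines a flow on $I(A)$. To an initial value $\xi$ we assign the real analytic plane curve $\Gamma$ with arc length $s$ and curvature $\kappa(s)$, starting at $0$ in the direction $\qi$. Its unit tangent is denoted by $T$. Finally, put
\[
\chi(\xi)=\big(\xi_1(0)+i\xi_2(0)\big)/\xi_3(0).
\]
On the circular branch $I(A)=\{\lambda\qi+\qk\}$ and $\chi=1$.

\begin{prop}\label{prop:float}
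Let $(\bx,\alpha)$ lie on a branch. For every $\xi\in I(A)$ the curve $\Gamma$ closes smoothly after length $2\pi$. Suppose also that $|\chi-1|<\eps$ on $I(A)$, where $\eps$ is sufficiently small, uniformly for $\alpha$ in a compact subset of $(0,\pi/2)$. Then $\Gamma$ bounds an $O(\eps)$-round body which floats in every position at density $q'(0)/p'(0)$.
\end{prop}

Let $F(s,\lambda)$ solve $\partial_sF=FU$, $F(0)=1$, so that $\xi(s)=F^{-1}\xi F$. The proof starts by evaluating $F$ at $s=2\pi$ and $s=2\alpha$.

\begin{lem}\label{lem:mono}
The functions
\[
M=\exp(p\,\xi/\eta),\qquad N=(1+z/\mu)^{1/2}\exp(q\,\xi/\eta)
\]
are entire in $\lambda$. Moreover $F(2\pi)=M$, and $F(2\alpha)^{-1}N$ is a polynomial in $\lambda$ of degree at most one.
\end{lem}

\begin{proof}
Since $(\xi/\eta)^2=-1$, the first claim concerns the scalar functions
\[
\cos p,\qquad \frac{\sin p}{\eta},\qquad (1+z/\mu)^{1/2}\cos q,\qquad (1+z/\mu)^{1/2}\,\frac{\sin q}{\eta}.
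\]
They are holomorphic in each $D_j$ by \eqref{eq:local} and \eqref{eq:closing}, and they continue across the ray by \eqref{eq:jump}. They are bounded near $-r$, and also near $-\mu$ because $e^{\pm iq}=O(|z+\mu|^{-1/2})$. Hence they are entire.

The function $B=F^{-1}\exp(sz^{-g}\xi/2)$ satisfies $\partial_sB=(z^{-g}\xi(s)/2-U)B$, and the coefficient on the right is $O(1/\lambda)$. So $B=1+O(1/\lambda)$ for bounded $s$. At infinity $\xi/\eta$ is bounded, and \eqref{eq:infty} gives $p-\pi z^{-g}\eta=O(1/\lambda)$ and $q-\alpha z^{-g}\eta=O(1)$. Therefore $F(2\pi)^{-1}M=1+O(1/\lambda)$ and $F(2\alpha)^{-1}N=O(\lambda)$. Now apply Liouville's theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:float}]
Put $F_0=F|_{\lambda=0}$ and $\Phi=FF_0^{-1}$. Then $T=F_0\qi F_0^{-1}$ and $\partial_s\Phi=\frac\lambda2\Phi T$.

For any plane path $\gamma$ starting at $0$, solve $d\Phi=\frac\lambda2\Phi\,d\gamma$ by iteration. The first two iterated integrals are $\gamma$ and $-\frac12|\gamma|^2+2a(s)\qk$, where $a(s)=\frac12\int\gamma\times d\gamma$. Suppose $\gamma$ is closed. Let $a$ and $m$ be the area and first moment which it encloses, counted with winding number. Green's theorem gives $\oint|\gamma|^2d\gamma=2\qk m$ and $\oint a(s)\,d\gamma=-\frac32m$. The final value of $\Phi$ is therefore
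\begin{equation}\label{eq:hol}
1+\tfrac12\lambda^2\qk\,(a-\lambda m)+O(\lambda^4).
\end{equation}

By Lemma~\ref{lem:mono} and $p(0)=\pi$ we have $\xi(2\pi)=\xi$, $F_0(2\pi)=-1$ and
\[
\Phi(2\pi)=1+p'(0)\lambda^2\xi/\eta+O(\lambda^4).
\]
So $\kappa$ and $T$ are periodic, and $\Gamma(2\pi)=0$. Compare this with \eqref{eq:hol}, using $\xi/\eta=\qk$ at $\lambda=0$. We find that $\Gamma$ encloses area $2p'(0)$, and that its centroid $G$ satisfies
\begin{equation}\label{eq:centre}
\xi/\eta=\qk-\lambda\qk G+O(\lambda^2).
\end{equation}

Next, $q(0)=0$ gives $N=1+O(\lambda^2)$. By Lemma~\ref{lem:mono} this forces
\[
N=\Phi(2\alpha)(1-\lambda\ell e),\qquad \Gamma(2\alpha)=2\ell e,\quad |e|=1,
\]
and taking determinants shows that $\ell^2=1/\mu$. Now
\[
1-\lambda\ell e=(1+\ell^2z)^{1/2}\exp(-\lambda\ell e)\big(1+\tfrac13\lambda^3\ell^3e+O(\lambda^5)\big).
\]
The product $\Phi(2\alpha)\exp(-\lambda\ell e)$ belongs to the loop formed by the arc $\Gamma[0,2\alpha]$ and its chord. Let $V$ and $m$ be the area and moment of this loop. By \eqref{eq:hol} and \eqref{eq:centre},
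\[
q'(0)\lambda^2(\qk-\lambda\qk G)=\tfrac12\lambda^2\qk(V-\lambda m)+\tfrac13\lambda^3\ell^3e+O(\lambda^4).
\]
Hence
\begin{equation}\label{eq:equil}
V=2q'(0),\qquad VG-m=\tfrac23\ell^3\,\qk e .
\end{equation}
Applying this to $\xi(s)$ gives the same conclusions for every arc $\Gamma[s,s+2\alpha]$.

In complex notation, \eqref{eq:centre} applied to $\xi(s)$ says that $\chi(\xi(s))=i(\Gamma-G)/T$. If $|\chi-1|<\eps$, then $|\Gamma-G|=1+O(\eps)$ and $\partial_s\log(\Gamma-G)=i+O(\eps)$. So $\Gamma$ winds exactly once round $G$, and is $O(\eps)$-close in $C^1$ to a unit speed circle. It bounds an $O(\eps)$-round body $K$. For small $\eps$, the line through $\Gamma(s)$ and $\Gamma(s+2\alpha)$ meets $\Gamma$ nowhere else, so the loop above bounds the intersection of $K$ with a half-plane. The chord takes every direction as $s$ varies, and in each direction only one half-plane cuts off area $V$. Thus \eqref{eq:equil} is the condition for floating in every position.
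\end{proof}

\subsection{The number of parameters.}

Let $I^+(A)$ be the open subset of $I(A)$ on which all roots of $\xi_1+i\xi_2$ lie in the open upper half-plane. Call a real polynomial $w$ of degree at most $g$ \emph{admissible} for $A$ if $w(0)=\eta(0)$ and $(A-w^2)/z$ is positive on $\R$. The admissible polynomials form an open subset of a $g$-dimensional affine space. By factorising $(A-w^2)/z$ we see that $\xi\mapsto\xi_3$ identifies $I^+(A)$ analytically with this set.

\begin{lem}\label{lem:adm}
If $w$ is admissible for $A$ and $z_*,t_*>0$, then $w\cdot\big(z-\sqrt{z_*^2+t_*}\big)$ is admissible for $A\cdot\big((z-z_*)^2+t_*\big)$.
\end{lem}

\begin{proof}
Write $l=z-\sqrt{z_*^2+t_*}$. Then $(z-z_*)^2+t_*=l^2+\sigma z$ with $\sigma>0$. If $A=w^2+zW$, then
\[
A(l^2+\sigma z)-w^2l^2=z\big(W(l^2+\sigma z)+\sigma w^2\big),
\]
and the last factor is positive on $\R$.
\end{proof}

Starting from $w=\sqrt r$, we deduce that $I^+(A)$ is non-empty at every point of a branch.

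\begin{lem}\label{lem:family}
Under the hypotheses of Proposition~\ref{prop:float}, with $g\ge1$, the set $I(A)$ yields a real $(g-1)$-dimensional family of bodies, no two of which are similar.
\end{lem}

\begin{proof}
The function $\kappa(s)$ determines $\xi$. Indeed, suppose that two distinct solutions $\xi,\hat\xi$ have the same curvature, and let $Y(s)\lambda^m$ be the top term of $\xi-\hat\xi$. The Lax equation gives $[Y,\qi]=0$, and the top term of $|\xi|^2-|\hat\xi|^2=0$ gives $\langle Y,\qi\rangle=0$. This is a contradiction.

The flow has period $2\pi$, and the involution $\xi_2\mapsto-\xi_2$ reverses it. Together they give an action of $O(2)$ on $I(A)$. All the bodies have perimeter $2\pi$, so similar bodies have curvatures related by $s\mapsto\pm s+s_0$, and hence come from one orbit. The translates of $I^+(A)$ form a $g$-dimensional manifold on which $O(2)$ acts. A slice at a principal orbit has dimension at least $g-1$ and meets each orbit at most once.
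\end{proof}

\section{Variation of periods.}

Throughout this section we fix a branch $\bx(\alpha)$ of genus $g$ over an interval $J$, with density $\delta(\alpha)$, and a compact interval $J'\subset J$. For integers $n>0$ and $k$ we write
\[
\alpha_{nk}=\frac{(2k+1)\pi}{2n},\qquad \tau=n^{-2}.
\]

\begin{prop}\label{prop:open}
There are positive constants $t_0,n_0,C$ with the following property. Whenever $n\ge n_0$ and $\alpha_{nk}\in J'$, there is an analytic curve of solutions of genus $g+1$, parametrised by $t\in[0,t_0]$, whose parameters are $\alpha=\alpha(t)$ and $(\bx,\zeta/\tau,t/\tau^2)$, such that
\begin{enumerate}
\item[(i)] $|\alpha-\alpha_{nk}|\le C\tau$ and $|\bx-\bx(\alpha)|+|\zeta-1|\le C(t+\tau)$;
\item[(ii)] the part $0<t<t_0$, reparametrised by $\alpha$, is a branch;
\item[(iii)] its density $\hat\delta(t)$ satisfies $|\hat\delta-\delta(\alpha_{nk})|\le C\tau$ and $|d\hat\delta/dt|\ge\tau/C$.
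\end{enumerate}
\end{prop}

The essential point is that $t_0$ does not depend on $n$. The proof rests on two lemmas. The first holds in any genus, and supplies the derivatives we need. A dot denotes differentiation along a family, at fixed $z$.

\begin{lem}\label{lem:whitham}
Along any differentiable family of solutions of \eqref{eq:closing},
\begin{equation}\label{eq:whitham}
\dot p\,q'-\dot q\,p'=-\frac{\pi\dot\alpha}{2}\,\frac{z}{z+\mu}.
\end{equation}
Consequently, where $p'(0)\ne0$ the density satisfies
\begin{equation}\label{eq:ddelta}
\dot\delta=\frac{\pi\dot\alpha}{2\mu\,p'(0)^2},
\end{equation}
and where $t_j=0$ we have
\begin{equation}\label{eq:node}
\dot t_j\,(p'q''-p''q')(z_j)=-2\pi\dot\alpha\,\frac{z_j}{z_j+\mu}.
\end{equation}
\end{lem}

\begin{proof}
Let $\Omega$ be the left side of \eqref{eq:whitham}. In $D_j$ use \eqref{eq:local} and drop the index. Since $p_j$ and $q_j$ are constant along the family,
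\begin{equation}\label{eq:Omega}
\Omega=\omega\dot\omega\,(PQ'-QP')+\omega\omega'\,(\dot PQ-\dot QP)+\omega^2(\dot PQ'-\dot QP').
\end{equation}
This is holomorphic in $D_j$, because $\omega^2$ is a polynomial. The same formula with $\omega=\sqrt{z+r}$ shows that $\Omega$ is holomorphic at $-r$. By \eqref{eq:jump}, each of $\dot p,\dot q,p',q'$ changes sign across the ray, so $\Omega$ continues across it. At $-\mu$ it has at most a simple pole. It tends to $-\pi\dot\alpha/2$ at infinity by \eqref{eq:infty}, and it vanishes at $0$ by \eqref{eq:closing}. This proves \eqref{eq:whitham}.

Differentiating at $z=0$ gives $\Omega'(0)=-p'(0)^2\dot\delta$, which yields \eqref{eq:ddelta}. When $t_j=0$, at $z=z_j$ we have $\omega\dot\omega=\dot t_j/2$ and $\omega\omega'=\omega^2=0$. There also $P=p'$ and $P'=p''/2$, and likewise for $Q$. So \eqref{eq:Omega} gives \eqref{eq:node}.
\end{proof}

Now consider genus $g+1$ parameters $(\bx,\zeta/\tau,t/\tau^2)$, without imposing the closing conditions. Here $\alpha$ is near $J'$, $\bx$ is near $\bx(\alpha)$, $\zeta$ is near $1$, $|t|$ is small, and $\tau$ is for the moment any small positive number. The new disc is $D_{g+1}=\{|\tau z-1|\le1/2\}$.

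\begin{lem}\label{lem:analytic}
For $|t|$ and $\tau$ small, the period matrix is invertible. The quantities
\[
p(0),\quad q(0),\quad p'(0),\quad q'(0),\quad c,\quad p_j,\ q_j\ \ (j\le g)
\]
extend analytically in $(\bx,\alpha,\zeta,t,\tau)$ to $\tau=0$, and at $t=0$ they equal the corresponding quantities for $(\bx,\alpha)$ in genus $g$. So also $\sqrt\tau\,p_{g+1}$ extends analytically, and equals $\pi\sqrt\zeta$ at $t=\tau=0$. Finally,
\begin{equation}\label{eq:phi}
q_{g+1}=\frac\alpha\pi\,p_{g+1}-\frac\pi2+\sqrt\tau\,\varphi ,
\end{equation}
where $\varphi$ is analytic up to $\tau=0$.
\end{lem}

\begin{proof}
Put $v=\tau z$ and $\omega(v)=\sqrt{(v-\zeta)^2+t}$. Let $\eta_0$ be the genus $g$ function belonging to $\bx$, so that $\tau\eta=\eta_0(z)\,\omega(\tau z)$. Then
\[
dp=\frac{\frac\pi2\tau z^{g+1}+B_1(z)}{\eta_0(z)\,\omega(\tau z)}\,dz,\qquad
dq=\frac{\frac\alpha2\tau z^{g+2}+B_2(z)}{(z+\mu)\,\eta_0(z)\,\omega(\tau z)}\,dz,
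\]
for polynomials $B_1=\beta_1z^g+\dots$ and $B_2=\beta_2z^{g+1}+\dots$. For bounded $z$ these expressions are analytic at $\tau=0$. In the variable $v$ they become
\begin{align*}
\sqrt\tau\,dp&=\Big(\frac\pi2v+\frac{B_1}{z^g}\Big)\frac{z^{g+1/2}}{\eta_0}\,\frac{dv}{\sqrt v\,\omega(v)},\\
\sqrt\tau\,dq&=\Big(\frac\alpha2v+\frac{B_2}{z^{g+1}}\Big)\frac{z}{z+\mu}\,\frac{z^{g+1/2}}{\eta_0}\,\frac{dv}{\sqrt v\,\omega(v)}.
\end{align*}
Every factor written in terms of $z$ is a holomorphic function of $1/z=\tau/v$ near $0$. So for $v$ bounded away from $0$, these expressions too are analytic at $\tau=0$. Their limits are differentials on the curve $y^2=v\,\omega(v)^2$, which is elliptic for $t\ne0$.

It follows that \eqref{eq:norm} is a linear system for the coefficients of $B_1$ and $B_2$ which is analytic at $\tau=0$. At $\tau=0$ the conditions on $\partial D_{g+1}$ are
\[
\oint\Big(\frac\pi2v+\beta_1\Big)\frac{dv}{\sqrt v\,\omega}=0,\qquad
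\oint\Big(\frac\alpha2v+\beta_2\Big)\frac{dv}{\sqrt v\,\omega}=0 .
\]
For small $t$ they determine $\beta_1$ and $\beta_2$, and give $\beta_2=\alpha\beta_1/\pi$. The other conditions then determine the remaining coefficients, because the genus $g$ period matrix is invertible. So the system is invertible near $t=\tau=0$, and its solution is analytic. This gives the analyticity of $p(0)$, $q(0)$, $p'(0)$, $q'(0)$, and of $p_j,q_j$ for $j\le g$. It also gives that of
\[
c=\frac{2}{\pi\tau}\Big(\beta_2-\frac\alpha\pi\beta_1\Big)-\frac{\alpha\mu}\pi .
\]
At $t=0$ the genus $g$ differentials satisfy all of \eqref{eq:norm}, so by uniqueness they are $dp$ and $dq$.

On the annulus $1/4<|v|<2/3$, each of $\sqrt\tau\,dp$ and $\sqrt\tau\,dq$ is $dv/\sqrt v$ times a Laurent series in $v$. Integrate these series term by term. By \eqref{eq:jump}, the results are exactly $\sqrt\tau\,p$ and $\sqrt\tau\,(q+\pi/2)$. Continuing round $\partial D_{g+1}$, we see that $\sqrt\tau\,p_{g+1}$ and $\sqrt\tau\,(q_{g+1}+\pi/2)$ are analytic at $\tau=0$. At $\tau=0$ the second is $\alpha/\pi$ times the first, since the same is true of the differentials. This gives \eqref{eq:phi}. At $t=\tau=0$ we have $\sqrt\tau\,p=\pi\sqrt v$, whose value at the node is $\pi\sqrt\zeta$.
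\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:open}]
First impose the $2g+2$ closing conditions of the given branch, together with $\sqrt\tau\,p_{g+1}=\pi$. At $t=\tau=0$ these are solved by $\bx=\bx(\alpha)$, $\zeta=1$, and by Lemma~\ref{lem:analytic} their Jacobian in $(\bx,\zeta)$ is invertible there. The implicit function theorem gives $(\bx,\zeta)$ as an analytic function of $(\alpha,t,\tau)$, for $\alpha$ in a neighbourhood of $J'$ and small $t,\tau$. When $t=0$ we have $\bx=\bx(\alpha)$. From now on we regard $\varphi$ as a function of $(\alpha,t,\tau)$.

Take $\tau=n^{-2}$, so that $p_{g+1}=n\pi$. By \eqref{eq:phi}, the one remaining condition $q_{g+1}=k\pi$ is
\begin{equation}\label{eq:last}
\alpha+\tau\varphi(\alpha,t,\tau)=\alpha_{nk}.
\end{equation}
For large $n$ this has an analytic solution $\alpha(t)$ on an interval $|t|\le t_0$ independent of $n$ and $k$. It satisfies (i), and
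\begin{equation}\label{eq:dalpha}
\frac{d\alpha}{dt}=-\frac{\tau\,\partial_t\varphi}{1+\tau\,\partial_\alpha\varphi}.
\end{equation}

We compute $\partial_t\varphi$ at the nodal curve $t=0$. There $p$ and $q$ belong to the given branch, and $z_{g+1}=\tau^{-1}(1+O(\tau))$. Hence
\[
(p'q''-p''q')(z_{g+1})=\big(p'^2\,(q'/p')'\big)(z_{g+1})=-\frac{\pi^2c}{4}\,\tau^3\,(1+O(\tau)).
\]
Since $dt_{g+1}/dt=\tau^{-2}$, equation \eqref{eq:node} gives
\[
\frac{d\alpha}{dt}(0)=\frac{\pi c}{8}\,\tau\,(1+O(\tau)).
\]
Compare this with \eqref{eq:dalpha}, letting $n\to\infty$ with $\alpha_{nk}$ tending to any chosen point of $J'$. We obtain
\[
\partial_t\varphi(\alpha,0,0)=-\pi c(\alpha)/8\neq0\qquad(\alpha\in J').
\]
After decreasing $t_0$ and increasing $n_0$, it follows that $|d\alpha/dt|/\tau$ is bounded above and below by positive constants. By Lemma~\ref{lem:analytic} we may also assume that $p'(0)$ and $|c|$ are bounded above and below by positive constants.

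The Jacobian of the full system is invertible, because eliminating $(\bx,\zeta)$ leaves the single equation \eqref{eq:last}, and $\partial_t\varphi\ne0$. This proves (ii). Finally $\hat\delta(0)=\delta(\alpha(0))$, so (iii) follows from \eqref{eq:ddelta}.
\end{proof}

\section{Asymptotics.}

We must show that the new curves are close to the old ones in $C^1$, although their curvature is large. Consider a sequence of the solutions in Proposition~\ref{prop:open}, with
\[
t>0,\qquad t\to0,\qquad n\to\infty,\qquad \alpha\to\alpha_\infty\in J'.
\]
Let $A$ be their polynomials, and let $A_\infty$ be the polynomial of the given branch at $\alpha_\infty$.

\begin{prop}\label{prop:limit}
Along such a sequence the following hold.
\begin{enumerate}
\item[(i)] For any choice of $\xi\in I(A)$, a subsequence of $-\tau\xi$ converges coefficientwise to some $\xi^\infty\in I(A_\infty)$. Along it $\chi(\xi)\to\chi(\xi^\infty)$, and the curves $\Gamma$ converge in $C^1$ to the curve of $\xi^\infty$.
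\item[(ii)] Every $\xi^\infty\in I^+(A_\infty)$ is the limit of $-\tau\xi$ for some choice of $\xi\in I^+(A)$.
\item[(iii)] For all $\xi\in I(A)$, $\max_s|\kappa|\ge(\frac12+o(1))\,n\sqrt t$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Put $\tilde\xi=-\tau\xi$. Then $|\tilde\xi|^2=A_0(z)\big((\tau z-\zeta)^2+t\big)$, where $A_0\to A_\infty$. The polynomial
\[
\Xi(\Lambda)=n^{-2g-1}\tilde\xi(n\Lambda)
\]
has top term $-\qi\Lambda^{2g+3}$, and $|\Xi|^2\to\Lambda^{4g+2}(\Lambda^2-1)^2$. It is therefore bounded on $[0,1]$, so its coefficients are bounded. Any limit has real components whose squares sum to $\Lambda^{4g+2}(\Lambda^2-1)^2$, so it is divisible by $\Lambda^{2g+1}(\Lambda^2-1)$. Hence $\Xi\to\qi\Lambda^{2g+1}(1-\Lambda^2)$.

It follows that the coefficient of $\lambda^{2g+1}$ in $\tilde\xi$ tends to $\qi$, and that the two higher coefficients tend to $0$. The lower ones are bounded, since $|\tilde\xi|$ is bounded for $\lambda\in[0,1]$. Also $\tilde\xi_3(0)$ tends to the value of $\eta(0)$ for $A_\infty$. So a subsequence converges to an element $\xi^\infty$ of $I(A_\infty)$, and $\chi$ converges with it.

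The same argument applies to $\xi(s)$ for any choice of $s$, so its conclusions about the coefficients are uniform in $s$. Write
\[
F_0\tilde\xi(s)F_0^{-1}=\Phi^{-1}\tilde\xi\,\Phi=\sum_m\Psi_m(s)\lambda^m .
\]
The $\Psi_m$ are uniformly bounded, $\Psi_0$ is constant, and
\[
\partial_s\Psi_m=\tfrac12[\Psi_{m-1},T]\quad(1\le m\le2g+1),\qquad T=\Psi_{2g+1}+o(1).
\]
The coefficients belonging to $\xi^\infty$ satisfy the same closed system without the error term. By Gronwall's inequality the $\Psi_m$, and hence $T$, converge uniformly on $[0,2\pi]$.

(ii) Adjust the constant term of $\xi_3^\infty$ to obtain polynomials $w\to\xi_3^\infty$ which are admissible for $A_0$. Lemma~\ref{lem:adm} then gives $\xi\in I^+(A)$ with
\[
-\tau\xi_3=w\cdot\big(\sqrt{\zeta^2+t}-\tau z\big)\longrightarrow\xi_3^\infty .
\]
By (i), any limit of $-\tau\xi$ lies in $I(A_\infty)$. Its third component is $\xi_3^\infty$, and the roots of its polynomial $\xi_1+i\xi_2$ lie in the closed upper half-plane. Only $\xi^\infty$ has these properties.

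(iii) Take $\lambda=n(\zeta+i\sqrt t)^{1/2}$, so that $z$ is a root of $\omega_{g+1}^2$. By Lemma~\ref{lem:mono}, $F(2\pi)$ has trace $\pm2$ there. So $\partial_sy=yU$ has a non-zero row vector solution with $y(s+2\pi)=\pm y(s)$. This equation can be written
\[
\lambda y=-2(\partial_sy)\,\qi+\kappa\,y\,\qj .
\]
We may take $\qi,\qj,\qk$ to be unitary and skew-Hermitian, and then the operator $y\mapsto(\partial_sy)\qi$ is symmetric. Taking the $L^2$ inner product with $y$ gives $|\operatorname{Im}\lambda|\le\max|\kappa|$, as required.
\end{proof}

We now cover almost every density. Recall that a set $Z\subset\R$ is \emph{porous} if each of its points is the centre of arbitrarily short intervals which contain a subinterval, of a fixed proportion of their length, disjoint from $Z$. The proportion may depend on the point. Porous sets are nowhere dense, and have measure zero by the Lebesgue density theorem.

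Fix an open interval $J_0$ with rational endpoints and closure in $(0,\pi/2)$. Fix a rational $\eps>0$ small enough for Proposition~\ref{prop:float} on $J_0$. Call a branch \emph{good} if it lies over a subinterval of $J_0$ and $|\chi-1|<\eps$ on each of its sets $I(A)$. The circular branch over $J_0$ is good.

Take a good branch over $J$, and a compact interval $J'\subset J$ with rational endpoints. By Propositions~\ref{prop:open} and \ref{prop:limit}(i) there is an integer $m_0$ with the following property. For all integers $m\ge m_0$, $n\ge m$ and $k$ with $\alpha_{nk}\in J'$, the part
\[
\frac1{2m}<t<\frac1m
\]
of the curve in Proposition~\ref{prop:open} is a good branch. We call these branches \emph{children} of type $(J',m)$. Note that $\delta(\alpha)$ is a diffeomorphism onto its image, by \eqref{eq:ddelta}.

\begin{lem}\label{lem:porous}
Let $Z$ be the set of densities $\delta(\alpha)$, with $\alpha$ interior to $J'$ and $\alpha/\pi$ irrational, which are attained by no child of type $(J',m)$. Then $Z$ is porous.
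\end{lem}

\begin{proof}
Let $\delta(\alpha)\in Z$. Consecutive convergents of the continued fraction of $2\alpha/\pi$ have coprime numerators, so infinitely many convergents have odd numerator. Thus
\[
|\alpha-\alpha_{nk}|<\frac{\pi}{2n^2}
\]
for infinitely many pairs $(n,k)$, with $n\to\infty$. For large $n$ each such pair gives a child of type $(J',m)$. By Proposition~\ref{prop:open}(iii), its densities fill an interval of length at least $1/(2mCn^2)$ which lies within $O(n^{-2})$ of $\delta(\alpha)$. This interval is disjoint from $Z$.
\end{proof}

Let $\mathcal T$ consist of the circular branch over $J_0$, its children, their children, and so on. This collection is countable. Form the union of all the sets $Z$ of Lemma~\ref{lem:porous} and all the densities $\delta(\alpha)$ with $\alpha/\pi$ rational, over all branches in $\mathcal T$ and all choices of $J_0$ and $\eps$. Let $\caZ$ consist of the points of $(0,1)$ in this union or in its reflection under $\delta\mapsto1-\delta$, together with $1/2$. Then $\caZ$ is a countable union of porous sets. By taking $m\to\infty$ we obtain the following property.

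\begin{quote}
$(*)$\ If $\delta\notin\caZ$ is attained by a branch in $\mathcal T$ at $\alpha_\infty$, then it is attained by a sequence of children of that branch with $t\to0$, $n\to\infty$, $\alpha\to\alpha_\infty$ and $n\sqrt t\to\infty$.
\end{quote}

\begin{proof}[Proof of Theorem~\ref{th:ae}]
We may assume $\delta<1/2$. Choose $J_0$ with $\delta\in\delta_0(J_0)$, and take $\eps$ as small as we please. Starting from the circular branch and using $(*)$ repeatedly, we find that $\delta$ is attained by a good branch of each genus $g\ge1$. By Proposition~\ref{prop:limit}(iii) we may arrange that all its curves have $\max|\kappa|>1$, so that none is a circle. Proposition~\ref{prop:float} and Lemma~\ref{lem:family} now give a $(g-1)$-dimensional family of the required bodies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rough}]
With $\delta$, $J_0$ and $\eps$ as above, let $X_0$ be the set of curves $\Gamma$ which come from some $I^+(A)$ at a point of density $\delta$ on a branch in $\mathcal T$. Let $X$ be its closure in $C^1[0,2\pi]$, which is a non-empty complete metric space. Every curve in $X$ is a closed unit speed $C^1$ curve bounding an $O(\eps)$-round body. This body floats in every position at density $\delta$, because the areas, waterlines and centroids pass to the limit.

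The set $X_L$ of curves in $X$ whose unit tangent is $L$-Lipschitz is closed. By $(*)$ and Proposition~\ref{prop:limit}, every curve in $X_0$ is a limit of curves in $X_0$ with $\max|\kappa|\to\infty$. So $X_L$ has empty interior. By Baire's theorem some curve in $X$ lies in no $X_L$.
\end{proof}

\section{Exceptional densities.}

It remains to prove Theorem~\ref{th:isolated}. We use the following theorem of Cyr \cite{Cyr}: if $\alpha/\pi\in(0,1)$ is rational and different from $1/2$, then $\tan n\alpha\ne n\tan\alpha$ for every integer $n>1$. When the denominator of $\alpha/\pi$ is odd, $|\cos n\alpha|$ is also bounded away from zero. Together these facts give
\begin{equation}\label{eq:mult}
\inf_{|n|\ge2}\Big|\cos n\alpha-\cot\alpha\,\frac{\sin n\alpha}{n}\Big|>0 .
\end{equation}

Let $K$ be $\eps$-round and float in every position at density $\delta_0(\alpha)$. Rescale it to have area $\pi$, and write its boundary as the polar graph of $1+f$, with $\|f\|_{C^1}=O(\eps)$. Constants below depend only on $\alpha$. The conditions on the area and the centroid show that the Fourier coefficients $f_0$ and $f_{\pm1}$ are $O(\eps\|f\|_2)$.

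Let the submerged part in the direction $\phi$ be $K\cap\{x\cdot e^{i\phi}\ge h(\phi)\}$, and let $V$ be its area. For small $\eps$ the waterline crosses the boundary transversally at two points, with polar angles $\phi\pm a_\pm$ and at distance $L(\phi)$ apart. It is classical that $L$ is constant \cite{Aue}. Indeed, differentiating the area and moment of the submerged part shows that its centroid moves parallel to the waterline with speed $L^3/12V$. This centroid has the form $R(\phi)e^{i\phi}$, so $R$ is constant and equal to $L^3/12V$.

Put
\[
E(\phi)=|f(\phi+\alpha)|+|f(\phi-\alpha)|+\|f\|_2=O(\eps).
\]
Comparing areas with the unit disc gives $h-\cos\alpha=O(\|f\|_2)$. The equations $(1+f(\phi\pm a_\pm))\cos a_\pm=h$ then give $a_\pm-\alpha=O(E)$, and hence $f(\phi\pm a_\pm)=f(\phi\pm\alpha)+O(\eps E)$. Expanding the submerged area and the length of the waterline, we find
\begin{align*}
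2\sin\alpha\,(h-\cos\alpha)&=\int_{\phi-\alpha}^{\phi+\alpha}f+O(\eps E),\\
\sin\alpha\,(L-2\sin\alpha)&=f(\phi+\alpha)+f(\phi-\alpha)-2\cos\alpha\,(h-\cos\alpha)+O(\eps E).
\end{align*}
Therefore
\[
f(\phi+\alpha)+f(\phi-\alpha)-\cot\alpha\int_{\phi-\alpha}^{\phi+\alpha}f=\text{constant}+O(\eps E).
\]
The left side multiplies $f_n$ by twice the expression in \eqref{eq:mult}, and $\|E\|_2=O(\|f\|_2)$. Parseval's identity gives $\|f\|_2=O(\eps\|f\|_2)$, so $f=0$ when $\eps$ is small. This proves Theorem~\ref{th:isolated}.

\end{document}
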